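\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fB}{\mathfrak B}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\mathrm N}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}
\title{The multiple gamma functions and the periods of CM fields}
\author{Claude}
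\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G15, 11M35, 33B15, 11F27.}

\begin{abstract}
We prove a {\it Chowla--Selberg formula} for an arbitrary CM field $K$. Up to an
algebraic factor and a power of $\pi$, Shimura's period $p_K(\sigma,\sigma)$ is
a finite product of rational powers of values of the Barnes multiple gamma
function. This settles Yoshida's conjecture on absolute CM periods for quadratic
extensions of all totally real fields, and it gives the period of every K3
surface with complex multiplication.
\end{abstract}
\maketitle

\section{Introduction}
The multiple gamma function goes back to Barnes \cite{bar}. It entered number
theory through Shintani \cite{shi1}, \cite{shi2}, who expressed by its values
the derivative at $0$ of a partial zeta function of a totally real field $F$.
The case of equal periods was developed by Vign\'eras \cite{vig} and by Ueno and
Nishizawa \cite{un}, who obtained Stirling and Weierstrass formulas and named
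Shintani's work among the reasons for studying these functions. The basic
arithmetic question is what kind of numbers the values in Shintani's formula are.

For $F=\Q$ there are two classical answers. The reflection formula shows that
some products of gamma values are algebraic, and the Chowla--Selberg formula
\cite{sc} shows that others are periods of elliptic curves with complex
multiplication. The first answer is generalized by the conjectures of Stark and
Shintani. Radchenko and Wheeler \cite{rw} have recently proved the algebraicity
which these conjectures predict for real quadratic fields.

The second answer is generalized by a conjecture of Yoshida \cite{yos}. He split
Shintani's formula into $n=[F:\Q]$ pieces, one for each real embedding of $F$,
and predicted that a single piece gives a single period of a CM field $K$
abelian over $F$. This is known for $F=\Q$, by work of Anderson \cite{and} and
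Yoshida. When $K/F$ is quadratic, the {\it product} of the $n$ predicted
identities follows from the averaged form of Colmez's conjecture \cite{col},
proved by Andreatta, Goren, Howard and Madapusi Pera \cite{aghm} and by Yuan and
Zhang \cite{yz}. That formula sees only an $L$-function, and it does not separate
the embeddings. As far as we know, the individual identities have remained open
even for general quartic CM fields.

In this paper we prove them. If $K$ is any CM field, $F$ its maximal real
subfield, $\chi$ the character of $K/F$ and $\sigma$ an embedding of $K$, then
\begin{equation}\label{intro}
 \pi\,p_K(\sigma,\sigma)^2\ \in\ \Qb^{\times}\cdot
 \exp\left(\frac{Y(\chi,\sigma)}{L(0,\chi)}\right),
\end{equation}
where $Y(\chi,\sigma)$ is Yoshida's invariant. We also replace the exponential by
an explicit product of multiple gamma values with no correction terms
(Theorem \ref{main}). Yoshida's conjecture follows for all extensions $K/F$ of
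exponent two. We do not treat characters of order greater than two, and we do
not determine the algebraic factor.

The proof evaluates a Borcherds product at the big CM points of Bruinier, Kudla
and Yang \cite{bky}. As in \cite{sch}, \cite{bky}, this is done by Stokes'
theorem, and it requires a modular form whose $\bar\tau$-derivative is a sum of
theta functions. In \cite{bky} that form is the derivative of an Eisenstein
series, which forces a sum over all real places of $F$. Our main step is to
construct from a cone decomposition a modular form $\cE$ which belongs to
{\it one} place. At one cusp its holomorphic Fourier coefficients are logarithms
of algebraic numbers. At another its constant term consists of logarithms of
multiple gamma values.

Several ingredients of the construction come from earlier work. The Gaussian
differential form is the one used for Eisenstein cocycles by Bergeron, Charollois
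and Garc\'{\i}a \cite{bcg}, and for diagonal restrictions of Eisenstein series by
Branchereau \cite{bra}. The idea of inserting a logarithm into a theta integral
appears, for real quadratic fields, in Charollois--Li \cite{cl} and
Bruinier--Li--Yang \cite{bly}. Smoothing at primes of degree one is taken from
\cite{cn}, \cite{cd}.

The plan is the following. Section 2 surveys the multiple gamma function, CM
periods and Borcherds products. In Section 3 we construct $\cE$ and find its
Fourier expansion. In Section 4 we compute its constant term at the second cusp.
In Section 5 we prove the formula \eqref{intro} and give some consequences.

\section{A survey of the multiple gamma function and the CM periods}
We write $\alpha\sim\beta$ if $\alpha/\beta\in\Qb^\times$. The logarithms of
positive real algebraic numbers form a $\Q$-vector space $\Lambda$, and $\equiv$
between real numbers means congruence modulo $\Lambda$. We put
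$e(x)=e^{2\pi ix}$ and $\tau=\xi+iy$. Euler's constant is $\gamma$.

\subsection{The Barnes multiple gamma function}
For positive $z,v_1,\dots,v_r$ put
$$\zeta_r(s,z;v_1,\dots,v_r)=\sum_{k_1,\dots,k_r\ge0}(z+k_1v_1+\dots+k_rv_r)^{-s}.$$
This continues meromorphically in $s$ and is regular at $s=0$. We use the
normalization
$$\Gamma_r(z;v_1,\dots,v_r)=\exp\zeta_r'(0,z;v_1,\dots,v_r).$$
Thus $\Gamma_1(z;1)=\Gamma(z)/\sqrt{2\pi}$.

\subsection{The Shimura period symbol}
Let $K$ be a CM field. Shimura \cite[\S32]{shim} defined numbers
$p_K(\sigma,\sigma')\in\C^\times/\Qb^\times$ for embeddings
$\sigma,\sigma':K\to\C$. Extended multiplicatively to sums of embeddings, they
have the following properties.
\begin{enumerate}
\item Let $A/\Qb$ be an abelian variety of CM type $(K,\Phi)$ and
$\sigma\in\Phi$. The nonzero periods of a $\Qb$-rational holomorphic $1$-form on
which $K$ acts through $\sigma$ are $\sim\pi\,p_K(\sigma,\Phi)$.
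\item $p_K(\bar\sigma,\sigma')\sim p_K(\sigma,\bar\sigma')\sim
p_K(\sigma,\sigma')^{-1}$.
\item If $K_0\subset K$ is a CM subfield, then
$p_{K_0}(\sigma|_{K_0},\sigma_0)\sim\prod_{\sigma'|_{K_0}=\sigma_0}
p_K(\sigma,\sigma')$.
\end{enumerate}
Applying (1) and (2) to the complex conjugate of $A$, one sees that the periods
are $\sim$ their complex conjugates. In particular
$p_K(\sigma,\sigma)\sim|p_K(\sigma,\sigma)|$. The next lemma is standard.

\begin{lem}\label{period}
Let $M$ be a rational Hodge structure which is a direct summand of a tensor
construction on the $H^1$ of an abelian variety over $\Qb$. Suppose that $M$ is
one-dimensional over $K$, with Hodge type $(1,-1)$ on the $\sigma$-eigenline,
$(-1,1)$ on the $\bar\sigma$-eigenline, and $(0,0)$ on the others. Then a
$\Qb$-rational de Rham generator of the $\sigma$-eigenline is
$\pi\,p_K(\sigma,\sigma)^2$ times an element of $M\otimes\Qb$.
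\end{lem}
\begin{proof}
Take a CM type $\Phi\ni\sigma$, and let $\Phi'$ be obtained by replacing $\sigma$
by $\bar\sigma$. Let $A,A'$ be abelian varieties over $\Qb$ of these types. Then
$M\cong\mathrm{Hom}_K(H^1(A'),H^1(A))$ as Hodge structures with $K$-action. By
Deligne's theorem on absolute Hodge cycles \cite{del}, this isomorphism respects
the de Rham $\Qb$-structures. The period of the $\sigma$-eigenline of $H^1(A)$ is
$\pi p_K(\sigma,\Phi)$. By the polarization, that of $H^1(A')$ is
$2\pi i/(\pi p_K(\bar\sigma,\Phi'))\sim p_K(\sigma,\Phi')$. The quotient is
$\sim\pi p_K(\sigma,\sigma)/p_K(\sigma,\bar\sigma)\sim\pi p_K(\sigma,\sigma)^2$.
\end{proof}

\subsection{The Yoshida invariant}
Let $F$ be totally real of degree $n$, with ring of integers $\cO$ and group of
totally positive units $U$. We embed $F$ in $\R^n$ by
$a\mapsto(a^{(1)},\dots,a^{(n)})$, so that $a\cdot b=\Tr(ab)$. The first
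embedding is always the restriction of the given $\sigma$. The standard basis of
$\R^n$ is $e_1,\dots,e_n$.

A {\it Shintani domain} $D$ is a fundamental domain for $U$ on $\R_+^n$ which is a
finite disjoint union of relatively open simplicial cones with generators in $F$.
Let $c$ be a narrow ray class modulo $\ff$, and choose an integral ideal $\fc$,
divisible by $\ff$, in the narrow ideal class of $c$. For $s\in\C^n$ put
$$Z_c(s)=\sum_{b\in D\cap\fc^{-1},\ b\fc\in c}b^{-s},\qquad
b^{-s}:=\prod_{k=1}^n(b^{(k)})^{-s_k}.$$
Yoshida's invariant (\cite[Ch.~III]{yos}; see also \cite[\S2]{kas}) is
$X(c,\sigma)=G+V+W$, where
\begin{align*}
G&=\frac{d}{dt}Z_c(te_1)\Big|_{t=0},\qquad
W=-\frac1n\,\zeta(0,c)\log\Nm\fc,\\
V&=\frac2n\sum_{l\ge2}v_{1l}-\frac2{n^2}\sum_{k<l}v_{kl},\\
v_{kl}&=\frac{d}{dt}\big\{Z_c(te_k+te_l)-Z_c(te_k)-Z_c(te_l)\big\}\Big|_{t=0}.
\end{align*}
The main term $G$ is a finite sum of logarithms of multiple gamma values. We use
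two results of Yoshida, both recalled in \cite[\S2]{kas}. First, $Z_c(te_k)$ takes
the rational value $\zeta(0,c)$ at $t=0$, for every $k$
\cite[Ch.~IV, Cor.~6.3]{yos}. Second, $X(c,\sigma)$ modulo $\Lambda$ is independent
of $D$ and $\fc$ \cite[Ch.~III, \S\S3.6--3.7]{yos}.

For a character $\chi$ of conductor $\ff$, put
$Y(\chi,\sigma)=\sum_c\chi(c)X(c,\sigma)$. Let $K$ be a CM field abelian over $F$
with Galois group $H$. {\it Yoshida's conjecture}
\cite[Ch.~III, Conj.~3.9]{yos} asserts that for $h\in H$
\begin{equation}\label{conj}
p_K(\sigma,\sigma h)\sim\pi^{-\mu(h)/2}
\exp\left(\frac1{|H|}\sum_{\chi\ \mathrm{odd}}\chi(h)\,
\frac{Y(\chi,\sigma)}{L(0,\chi)}\right).
\end{equation}
Here $\mu(h)$ is $1$ for the identity, $-1$ for complex conjugation, and $0$
otherwise.

\begin{lem}\label{yoshida}
Let $\chi$ be quadratic, extended by zero to integral ideals not prime to $\ff$.
Let $\fc$ run over any fractional ideals representing the narrow ideal classes,
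and put
$$Z(s)=\sum_{\fc}\ \sum_{b\in D\cap\fc^{-1}}\chi(b\fc)\,b^{-s}.$$
As $t\to0$, $Z(t,\dots,t)$ tends to $L(0,\chi)$, and $(\partial_1Z)(t,\dots,t)$
tends to a number $\equiv Y(\chi,\sigma)$.
\end{lem}
\begin{proof}
Put $S=s_1+\dots+s_n$. Following Shintani \cite{shi1}, write
$\prod\Gamma(s_k)\cdot Z_c(s)$ as a Mellin transform over $\R_+^n$, and divide
$\R_+^n$ according to the largest coordinate. This gives
$Z_c=\sum_k(s_k/S)h_k(s)$ with $h_k$ holomorphic near $0$. By the first result of
Yoshida, $h_k(0)=\zeta(0,c)$ for all $k$. Hence
$$Z_c(s)=\zeta(0,c)+\frac1S\Big(\sum_{k,l}a_{kl}s_ks_l+\text{higher terms}\Big),
\qquad a_{kl}=a_{lk}.$$
Then $G=a_{11}$ and $v_{kl}=a_{kl}-(a_{kk}+a_{ll})/2$, so
$$G+V=\frac2n\sum_la_{1l}-\frac1{n^2}\sum_{k,l}a_{kl}
=\lim_{t\to0}(\partial_1Z_c)(t,\dots,t).$$
Since $W\in\Lambda$, the lemma holds when all $\fc$ are divisible by $\ff$.
Multiplying all $\fc$ by a positive integer $m$ multiplies $Z$ by $m^S$. This
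changes the second limit by $L(0,\chi)\log m\in\Lambda$, and the general case
follows.
\end{proof}

\subsection{The Borcherds products}
Let $(V,Q)$ be a rational quadratic space of signature $(2n-2,2)$, $n\ge2$, with
bilinear form $[\ ,\ ]$, and let $V_\Z$ be a lattice on which $Q$ is integral. Let
$z\subset V_\C$ be an isotropic line with $[z,\bar z]<0$. For $k\in V$ let $k_z$
be its projection to the negative plane defined by $z$. The theta functions
$$\theta_\alpha(\tau)=y\sum_{k\in\alpha+V_\Z}e(Q(k)\tau)\,e^{4\pi yQ(k_z)},
\qquad\alpha\in V_\Z^\vee/V_\Z,$$
form a vector $\vec\theta$ with $\vec\theta|_{n-2}\beta=\rho(\beta)\vec\theta$ for
$\beta\in\SL_2(\Z)$. Here $\rho$ is the Weil representation.

Let $\vec f=(f_\alpha)$ be a weakly holomorphic form of weight $2-n$ for the dual
representation, with integral Fourier coefficients $c(m,\alpha)$. Suppose that no
nonzero vector of $V$ is orthogonal to $z$. If $\mathcal F_T$ is the standard
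fundamental domain truncated at $y=T$, the regularized theta lift is
$$\Theta^{\rm reg}(\vec f,z)=\lim_{T\to\infty}\left(
\int_{\mathcal F_T}\sum_\alpha f_\alpha\theta_\alpha\,\frac{d\xi\,dy}{y^2}
-c(0,0)\log T\right).$$

The Shimura variety of $\mathrm{GSpin}(V)$ carries the line bundle
$\boldsymbol\omega$ of modular forms of weight one, whose fiber at $z$ is the line
$z$. Algebraically it is the step $F^1$ of the de Rham realization of $V$, a
direct summand of the endomorphisms of $H^1_{dR}$ of the Kuga--Satake abelian
scheme. We give it the metric $\|v\|^2=-[v,\bar v]/(4\pi e^\gamma)$.

\begin{thm}[Borcherds \cite{bor}; Howard--Madapusi Pera {\cite[Thm.~A]{hm}}]
\label{borcherds}
After $\vec f$ is multiplied by a positive integer, there is a rational section
$\Psi$ of $\boldsymbol\omega^{c(0,0)}$, defined over $\Q$, whose divisor is
supported on the special divisors and which satisfies
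$-\log\|\Psi(z)\|^2=\Theta^{\rm reg}(\vec f,z)$.
\end{thm}

\section{The Fourier expansion of $\cE(\tau)$}
From now on $K/F$ is a quadratic CM extension with character $\chi$ and conductor
$\ff$, and $n\ge2$. We call $\nu\in F$ {\it of type one} if $\nu^{(1)}<0$ and
$\nu^{(k)}>0$ for $k\ge2$.

\subsection{The cones and the test function}
Choose a $U$-invariant, locally finite decomposition of $\R_+^n$ into relatively
open rational simplicial cones, closed under taking faces and with finitely many
orbits \cite[Ch.~II]{amrt}. The group $U$ acts freely on the cones. Choose
generators of the rays in $\cO$, compatibly with $U$. A union $D$ of
representatives of the orbits is a Shintani domain.

The letter $C$ denotes an $n$-dimensional cone, with generators $v_1,\dots,v_n$ of
positive determinant and dual basis $v_1^*,\dots,v_n^*$. Relative to $C$ we use
the coordinates
$$a_i=a\cdot v_i\ \text{ for the letters }a,d,z,\qquad
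b_i=b\cdot v_i^*\ \text{ for the letters }b,x.$$

Choose two primes $\fp,\fq$ of $F$ of degree one, with $\chi(\fq)=-1$, lying over
distinct rational primes $p,q$. We require that $p,q$ be unramified in $K$ and
that all $v_i,v_i^*$ be units at the primes above $p$ and $q$. This excludes only
finitely many rational primes, so the choice is possible by Chebotarev's theorem.
Let $\fc$ run over representatives of the narrow ideal classes, prime to $pq\ff$.

For $b$ prime to $\ff$ we have $\chi(b\cO)=\sgn(\Nm b)\chi_\ff(b)$, where
$\chi_\ff$ is a character modulo $\ff$, extended by zero as usual. Define
$\phi=\sum_\fc\phi_\fc$ on $F\times F$ by
$$\phi_\fc(a,b)=\begin{cases}
\chi(\fc\fq)\chi_\ff(b)& a\in\fp^{-1}\fc\smallsetminus\fc,\quad
 b\in(\fc\fq)^{-1}\smallsetminus\fc^{-1},\\
0&\text{otherwise.}\end{cases}$$
This function is invariant under $(a,b)\mapsto(ua,u^{-1}b)$ for $u\in U$. On its
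support
\begin{equation}\label{support}
a_i\ne0\quad\text{and}\quad b_i\neq0\qquad\text{for every $C$ and every $i$.}
\end{equation}
Indeed, $av_i$ has valuation $-1$ at $\fp$ and is integral at the other primes
above $p$. As $F_\fp=\Q_p$, the trace $a_i$ has $p$-adic valuation $-1$. In the
same way $b_i$ has $q$-adic valuation $-1$.

Let $\hat\phi(a,d)$ be the finite adelic Fourier transform of $\phi$ in the second
variable. It is characterized by the Poisson formula
\begin{equation}\label{poisson}
\sum_d\hat\phi(a,d)f(d)=\sum_b\phi(a,b)\int_{\R^n}f(d)e(-b\cdot d)\,dd
\end{equation}
for Schwartz functions $f$. Put $\cO_p=\cO\otimes\Z_p$. The $p$-component of
$\hat\phi$ is the characteristic function of
$(\fp^{-1}\cO_p\smallsetminus\cO_p)\times\cO_p$. For $\beta\in\SL_2(\Z)$ put
$\hat\phi^\beta(a,d)=\hat\phi((a,d)\beta^{-1})$. Choose $N_1\ge3$, prime to $p$,
such that $\Gamma(N_1)$ fixes the prime-to-$p$ component of each $\hat\phi_\fc$.
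Then $\Gamma(N)$ fixes $\hat\phi$, where $N=pN_1$.

\subsection{The Gaussian form}
Let $h$ range over positive definite symmetric $n\times n$ matrices. For
$z\in\C^n$ and $y>0$ define an $n$-form in the variable $h$ by
$$\Omega(z,y)=\Big(\frac i2\Big)^ne^{-\pi w\cdot z}\,dw^{(1)}\wedge\dots\wedge
dw^{(n)},\qquad w=h\bar z/y.$$
It is closed, being the pull-back of a holomorphic $n$-form on $\C^n$. For
$a,b\in\R^n$ put
$$\omega_{a,b}(\tau)=\int_{\R^n}\Omega(a\tau+d,y)\,e(-b\cdot d)\,dd.$$
This is closed too. The map $h\mapsto uhu$, for $u\in U$, pulls $\omega_{a,b}$
back to $\omega_{ua,u^{-1}b}$.

\begin{lem}\label{flat}
Let $v_1,\dots,v_n$ be any basis of $\R^n$ of positive determinant, with
coordinates $a_i,b_i$ as above. On the set of matrices
$h=\sum t_iv_iv_i^{\,t}$, $t_i>0$,
$$\omega_{a,b}=e(a\cdot b\,\tau)\bigwedge_{i=1}^ne^{-\pi\eta_i^2}d\eta_i,\qquad
\eta_i=\sqrt y\,\big(a_i\sqrt{t_i}-b_i/\sqrt{t_i}\big).$$
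The integral of the $i$-th factor over $t_i>0$ is
$\varepsilon(a_i,b_i):=(\sgn a_i+\sgn b_i)/2$.
\end{lem}
\begin{proof}
The determinant of the basis appears once in $dw$ and once, inverted, in the
measure $dd$. So we may assume $n=1$ and $h=t$. Then
\begin{align*}
&\frac i2\int_\R e^{-\pi t|a\tau+d|^2/y}\,\frac{a\bar\tau+d}{y}\,e(-bd)\,dd\\
&\qquad=\frac12\sqrt{\frac yt}\Big(a+\frac bt\Big)e^{-\pi y(ta^2+b^2/t)}e(ab\xi)
=e(ab\tau)e^{-\pi\eta^2}\frac{d\eta}{dt}.
\end{align*}
As $t$ goes from $0$ to $\infty$, $\eta$ goes from $-\sgn(b)\infty$ to
$\sgn(a)\infty$, where $0\cdot\infty=0$.
\end{proof}

For $x=\sum x_iv_i$ in the closure of $C$ and $0\le\lambda\le1$ put
\begin{equation}\label{homotopy}
h(\lambda,x)=(1-\lambda)\sum_ix_i^2\,v_iv_i^{\,t}
+\lambda\sum_k(x^{(k)})^2e_ke_k^{\,t}.
\end{equation}
These formulas agree on common faces. They define a continuous map on
$[0,1]\times\R_+^n$, polynomial on each prism $[0,1]\times\overline C$, with
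$h(\lambda,ux)=u\,h(\lambda,x)\,u$. We pull all forms back by this map and orient
$[0,1]\times\R_+^n$ with $\lambda$ first.

The matrix \eqref{homotopy} degenerates when $\lambda=0$ and some $x_i=0$. To
control this, put $t_i=x_i^2+\lambda|x|^2$ on a fixed prism, and let $t_+$ and
$t_-$ be the largest and smallest $t_i$. Then $h$ lies between two constant
multiples of $\sum t_iv_iv_i^{\,t}$. Also $t_+$ is comparable to $|x|^2$ and to
each $(x^{(k)})^2$. The form $\omega_{a,b}$ is the Fourier transform of a
polynomial times a Gaussian. Hence the coefficients of our forms satisfy
\begin{align}
|\Omega(z,y)|&\ll\exp\Big(-\frac\kappa y\sum t_i|z_i|^2\Big),\label{est1}\\
|\omega_{a,b}|&\ll\exp\Big(-\kappa y\sum\big(t_ia_i^2+b_i^2/t_i\big)\Big),
\label{est2}
\end{align}
and so do their derivatives. Here $\kappa$ denotes a positive constant which may
change from line to line. The sign $\ll$ allows a factor polynomial in $y^{\pm1}$,
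$t_+$, $t_-^{-1}$ and the sizes of $z,a,b$.

We call a form {\it rapidly decreasing} if on each prism its coefficients and their
derivatives are $O((t_++t_-^{-1})^{-M})$ for every $M$. Stokes' theorem applies to
such a form on each prism, with no contribution from $x\to0$, from $x\to\infty$, or
from the degenerate locus. The side faces of adjacent prisms cancel. In
particular, a rapidly decreasing $U$-invariant $n$-form $I$ satisfies
\begin{equation}\label{stokes}
\int_{[0,1]\times D}dI=\int_{\{1\}\times D}I-\int_{\{0\}\times D}I.
\end{equation}

\subsection{The function $\cE(\tau)$}
Using \eqref{poisson}, define the $U$-invariant form
\begin{equation}\label{Theta}
\Theta(\tau)=\sum_{a,b}\phi(a,b)\,\omega_{a,b}(\tau)
=\sum_{a,d}\hat\phi(a,d)\,\Omega(a\tau+d,y).
\end{equation}
Put $g(x)=2\log x^{(1)}$, so that $g(ux)=g(u)+g(x)$. We define
\begin{equation}\label{defE}
\cE(\tau)=\int_{[0,1]\times D}dg\wedge\Theta(\tau)+\int_{\{0\}\times D}g\,\Theta(\tau).
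\end{equation}
Let $r_K(\fm)$ be the number of integral ideals of $K$ with relative norm $\fm$,
and let $\Gamma(0,x)=\int_x^\infty e^{-t}dt/t$.

\begin{prop}\label{fourier}
The function $\cE$ has weight $n$ for $\Gamma(N)$ and grows at most polynomially
at every cusp. It has the absolutely convergent expansion
$$\cE(\tau)=\sum_{m>0}B(m)e(m\tau)-\sum_{\nu\text{ \rm of type one}}
A(\nu)\,\Gamma(0,4\pi y|\nu^{(1)}|)\,e(\Tr(\nu)\tau),$$
where $B(m)\in\Lambda$ for all $m$, and
$$A(\nu)=2^n\big\{r_K(\nu\fp\fq)-r_K(\nu\fq)+r_K(\nu\fp)-r_K(\nu\cO)\big\}.$$
\end{prop}
\begin{proof}
By \eqref{support}, the numbers $a_i,b_i$ occurring in \eqref{Theta} are nonzero,
and they have bounded denominators. So
$$\sum\big(t_ia_i^2+b_i^2/t_i\big)\ge\kappa\big(t_++t_-^{-1}+|a|+|b|\big).$$
By \eqref{est2}, $\Theta$ is rapidly decreasing and \eqref{defE} may be integrated
term by term. Moreover $\cE(\tau)=O(y^M+y^{-M})$ for some $M$, uniformly in $\xi$.
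This gives polynomial growth at all cusps.

If $J$ is the automorphy factor of $\beta\in\SL_2(\Z)$ at $\tau$, then
$\Omega(z/J,y/|J|^2)=J^n\Omega(z,y)$. Hence $\Theta|_n\beta$ is given by the last
sum in \eqref{Theta} with $\hat\phi^\beta$ in place of $\hat\phi$. This proves the
modularity.

Now collect the terms in the $U$-orbit of one pair $(a,b)$. They contribute
$\phi(a,b)$ times
$$\int_{[0,1]\times\R_+^n}dg\wedge\omega_{a,b}
+\sum_{u\in U}\int_{\{0\}\times uD}(g-g(u))\,\omega_{a,b}.$$
We apply Stokes' theorem to $g\,\omega_{a,b}$ on every prism and add the results.
The sum converges absolutely by the estimate above. The expression becomes
\begin{equation}\label{orbit}
\int_{\{1\}\times\R_+^n}g\,\omega_{a,b}
-\sum_{u\in U}g(u)\sum_{C\subset D}\int_{\{0\}\times C}\omega_{ua,u^{-1}b}.
\end{equation}

By Lemma \ref{flat}, the last integral is
$e(a\cdot b\,\tau)\prod_i\varepsilon((ua)_i,(u^{-1}b)_i)$. It vanishes unless all
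the products $(ua)_i(u^{-1}b)_i$ are positive. Their sum is $m=a\cdot b$. So for a
given $m$ only finitely many terms survive, even after summing over the orbits,
and none survives if $m\le0$. They contribute an element of $\Lambda$ times
$e(m\tau)$.

The first integral in \eqref{orbit} is evaluated by Lemma \ref{flat} for the basis
$e_1,\dots,e_n$. It equals
$$e(a\cdot b\,\tau)\,J(y)\prod_{k\ge2}\varepsilon(a^{(k)},b^{(k)}),\qquad
J(y)=\int_{t=0}^\infty\log t\cdot e^{-\pi\eta^2}d\eta,$$
where $\eta=\sqrt y(a^{(1)}\sqrt t-b^{(1)}/\sqrt t)$. Put $\nu=ab$ and
$\eta_+=\sqrt y(a^{(1)}\sqrt t+b^{(1)}/\sqrt t)$. We have
$$\partial_y(e^{-\pi\eta^2}d\eta)=d\Big(\frac{\eta e^{-\pi\eta^2}}{2y}\Big),\qquad
\eta\,\frac{dt}t=2\,d\eta_+,\qquad \eta^2=\eta_+^2-4y\nu^{(1)}.$$
Therefore
$$J'(y)=-\frac1{2y}\big(\sgn a^{(1)}-\sgn b^{(1)}\big)e^{4\pi y\nu^{(1)}}.$$
As $y\to\infty$, the measure $e^{-\pi\eta^2}d\eta$ concentrates at
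$t=b^{(1)}/a^{(1)}$ if $\nu^{(1)}>0$, and tends to zero if $\nu^{(1)}<0$. Thus
$$J(y)=\sgn(b^{(1)})\cdot\begin{cases}\log(b^{(1)}/a^{(1)})&\nu^{(1)}>0,\\
-\Gamma(0,4\pi y|\nu^{(1)}|)&\nu^{(1)}<0.\end{cases}$$
There are finitely many orbits with $\nu$ totally positive of trace $m$, and they
again contribute an element of $\Lambda$ times $e(m\tau)$. The remaining nonzero
terms have $\nu$ of type one, and they give
$$A(\nu)=\sum_{(a,b)\bmod U,\ ab=\nu}\phi(a,b)\sgn(\Nm b).$$

Put $\fa=a\fp\fc^{-1}$ and $\fb=b\fc\fq$. The support conditions of $\phi_\fc$ say
that $\fa,\fb$ are integral, $\fp\nmid\fa$ and $\fq\nmid\fb$. Then
$\phi_\fc(a,b)\sgn(\Nm b)=\chi(\fb)$. For each of the $2^n$ signatures of $b$, an
ideal $\fb$ comes from exactly one $\fc$ and one $b$ modulo $U$. Hence
$$A(\nu)=2^n\sum_{\fa\fb=\nu\fp\fq,\ \fp\nmid\fa,\ \fq\nmid\fb}\chi(\fb).$$
Since $r_K(\fm)=\sum_{\fb\mid\fm}\chi(\fb)$ and $\chi(\fq)=-1$, this is the stated
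value. The series over $\nu$ converges absolutely, because its terms are bounded by
a polynomial in $|\nu|$ times $\exp(-2\pi y\sum|\nu^{(k)}|)$. So the series over
$m$ does too.
\end{proof}

\section{The constant term of $\cE(\tau)$ and the multiple gamma function}
Let $\mathcal K$ be the set of cusps of $\Gamma(N)$ of the form $\beta\infty$, where
\begin{equation}\label{cusp}
\beta\equiv1\pmod{N_1},\qquad
\beta\equiv\begin{pmatrix}0&*\\ *&0\end{pmatrix}\pmod p.
\end{equation}
The cusp $\infty$ is not in $\mathcal K$. For an integral ideal $\fb$ prime to $\fq$
put
$$\chi^*(\fb)=\begin{cases}(p-1)\chi(\fb)&\fp\mid\fb,\\
-\chi(\fb)&\fp\nmid\fb,\end{cases}$$
and put $\chi^*(\fb)=0$ for all other fractional ideals. Define
$$\psi_\fc(b)=\sgn(\Nm b)\,\chi^*(b\fc\fq),\qquad\psi=\sum_\fc\psi_\fc,\qquad
Z_\psi(s)=\sum_{b\in D}\psi(b)\,b^{-s},$$
with $\psi_\fc(0)=0$. The series $L^*(t)=\sum\chi^*(\fb)\Nm\fb^{-t}$ equals
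$$(\chi(\fp)p^{1-t}-1)(1+q^{-t})L(t,\chi).$$
Its value at $0$ is the nonzero rational number
$$R=2(p\chi(\fp)-1)L(0,\chi).$$
The purpose of this section is the following.

\begin{prop}\label{constant}
The function $Z_\psi$ is entire. If $\beta$ satisfies \eqref{cusp}, then
$$(\cE|_n\beta)(\tau)=R\,(\log y+\gamma+\log4\pi)-2\,\partial_1Z_\psi(0)+o(1)$$
as $y\to\infty$, uniformly in $\xi$.
\end{prop}

\subsection{Reduction to the terms with $a=0$}
Let $\phi^\beta$ correspond to $\hat\phi^\beta$ under \eqref{poisson}. Only the
$p$-component is changed by $\beta$. That of $\hat\phi^\beta$ is the characteristic
function of $\cO_p\times(\fp^{-1}\cO_p\smallsetminus\cO_p)$. The Fourier transform
of the second factor is $p\,\mathbf 1_{\fp\cO_p}-\mathbf 1_{\cO_p}$, so
$$\phi^\beta(0,b)=\psi(b).$$
Two support conditions survive. On the support of $\phi^\beta$ all $b_i$ are
nonzero, because the $q$-component is unchanged. On the support of $\hat\phi^\beta$
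all pairs $(a_i,d_i)$ are nonzero, because $\beta$ acts linearly on each pair.

Consider the part of $\Theta|_n\beta$ with $a\ne0$, for $y\ge1$ and $|\xi|\le N$.
Written as a sum over $(a,b)$, it is $\ll\exp(-\kappa(y+t_-^{-1}))$ by
\eqref{est2}, since $t_ia_i^2+b_i^2/t_i\ge\kappa$ for an index with $a_i\neq0$.
Written as a sum over $(a,d)$, it is $\ll\exp(-\kappa t_+/y)$ by \eqref{est1}, since
$|a_i\tau+d_i|\ge\kappa$ for all $i$. The geometric mean of the two bounds shows
that its contribution to $\cE|_n\beta$ is $O(y^Me^{-\kappa y})$.

For a real vector $a\in\R^n$ put
$$\Theta_a=\sum_b\psi(b)\,\omega_{a,b}(i)=\sum_d\hat\phi^\beta(0,d)\,\Omega(ia+d,1).$$
All $b_i$ and $d_i$ in these sums are nonzero. The same geometric mean gives
\begin{equation}\label{est3}
|\Theta_a|\ll\exp\Big(-\kappa\Big(t_++t_-^{-1}+\sum t_ia_i^2\Big)\Big),
\end{equation}
and likewise for derivatives, including those in $a$. This also holds with any
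$\psi_\fc$ in place of $\psi$. In particular the function
$$P(a)=\int_{\{0\}\times D}\Theta_a$$
is smooth on $\R^n$.

The part of $\Theta|_n\beta$ with $a=0$ depends only on $h/y$, and it equals
$\Theta_0$ for $y=1$. Substituting $x\mapsto\sqrt y\,x$, we obtain
\begin{equation}\label{reduce}
(\cE|_n\beta)(\tau)=P(0)\log y+c_0+o(1),
\end{equation}
where
$$c_0=\int_{[0,1]\times D}dg\wedge\Theta_0+\int_{\{0\}\times D}g\,\Theta_0.$$

\subsection{The values of $Z_\psi$}
Choose a positive integer $m_0$ such that $\psi$ is periodic under all $m_0v_i$.
Put $\Pi_C=\{\sum x_im_0v_i: 0<x_i\le1\}$.

\begin{lem}\label{zeta}
The function $Z_\psi$ is entire, $Z_\psi(0)=P(0)=R$, and
\begin{equation}\label{mellin}
\int_0^\infty P(re_1)\,r^{t}\,\frac{dr}r=(2\pi)^{-t}\,\Gamma(t)\,Z_\psi(te_1)
\qquad(t>0).
\end{equation}
Moreover
\begin{align}
\partial_1Z_\psi(0)&=\sum_{C\subset D}\ \sum_{b\in\Pi_C}\psi(b)
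\log\Gamma_n\big(b^{(1)};m_0v_1^{(1)},\dots,m_0v_n^{(1)}\big)\label{barnes}\\
&\equiv R\,Y(\chi,\sigma)/L(0,\chi).\label{compare}
\end{align}
\end{lem}
\begin{proof}
Let $a\ne0$ have nonnegative coordinates $a^{(k)}$. Then all $a_i$ are positive, and
\eqref{est2} allows termwise integration. By Lemma \ref{flat}, and since $\psi$
vanishes on the cones of lower dimension,
$$P(a)=\sum_{b\in D}\psi(b)\,e^{-2\pi a\cdot b}.$$
So $P$ is smooth on the closed orthant and decreases rapidly with all its
derivatives. Hence
$$Z_\psi(s)=\int_{\R_+^n}P(a)\prod_k
\frac{(2\pi a^{(k)})^{s_k}}{\Gamma(s_k)}\frac{da^{(k)}}{a^{(k)}}$$
continues to an entire function, and setting $s_k=0$ amounts to setting $a^{(k)}=0$.
This gives $Z_\psi(0)=P(0)$ and \eqref{mellin}. Splitting each cone into translates
of $\Pi_C$ writes $Z_\psi(te_1)$ as a sum of Barnes zeta functions, which gives
\eqref{barnes}.

For $\mathfrak n\in\{\cO,\fp,\fq,\fp\fq\}$, let $Z^{\mathfrak n}$ be the series of
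Lemma \ref{yoshida} for the representatives $\fc\fq\mathfrak n^{-1}$. The terms of
$Z^{\cO}$ with $\mathfrak n\mid b\fc\fq$ add up to $\chi(\mathfrak n)Z^{\mathfrak n}$.
Hence
$$Z_\psi=p\chi(\fp)\big(Z^{\fp}+Z^{\fp\fq}\big)-\big(Z^{\cO}+Z^{\fq}\big).$$
Lemma \ref{yoshida} now gives $Z_\psi(0)=R$ and \eqref{compare}.
\end{proof}

\subsection{The computation of $c_0$}
For $t>0$ consider the $n$-form
$$I(t)=\int_0^\infty(rx^{(1)})^{t}\,\Theta_{re_1}\frac{dr}r .$$
It is rapidly decreasing by \eqref{est3}. The unit $u$ pulls $\Theta_{re_1}$ back
to $\Theta_{ru^{(1)}e_1}$, so $I(t)$ is $U$-invariant. Each $\Theta_a$ is closed,
hence $dI(t)=\frac t2\,dg\wedge I(t)$.

As $t\to0$, both $tI(t)$ and $t\int_0^\infty r^t\Theta_{re_1}dr/r$ tend to
$\Theta_0$, with domination provided by \eqref{est3}. Therefore \eqref{stokes} gives
$$\int_{\{1\}\times D}I(t)-\int_{\{0\}\times D}I(t)\ \longrightarrow\
\frac12\int_{[0,1]\times D}dg\wedge\Theta_0 .$$
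Since $((x^{(1)})^t-1)/t\to g/2$, we also have
$$\int_{\{0\}\times D}I(t)-\int_0^\infty P(re_1)r^t\frac{dr}r\ \longrightarrow\
\frac12\int_{\{0\}\times D}g\,\Theta_0 .$$
Adding these and using \eqref{mellin}, we get
\begin{equation}\label{c0}
\frac{c_0}2=\lim_{t\to0}\left\{\int_{\{1\}\times D}I(t)
-(2\pi)^{-t}\Gamma(t)Z_\psi(te_1)\right\}.
\end{equation}

\begin{lem}\label{torus}
Put $\Gamma_\R(t)=\pi^{-t/2}\Gamma(t/2)$. Then
$\int_{\{1\}\times D}I(t)=\frac12R\,\Gamma_\R(t)$.
\end{lem}
\begin{proof}
We use Lemma \ref{flat} for the basis $e_1,\dots,e_n$ and integrate over $r$. On
$\lambda=1$, the term of $I(t)$ belonging to $b$ is $\psi(b)$ times
$$\frac12\left(\Gamma_\R(t+1)+\Gamma_\R(t)\frac{b^{(1)}}{x^{(1)}}\right)
\prod_{k\ge2}\frac{b^{(k)}}{x^{(k)}}\ \bigwedge_{k=1}^n
e^{-\pi(b^{(k)}/x^{(k)})^2}\frac{dx^{(k)}}{x^{(k)}}.$$
Multiply the part coming from $\psi_\fc$ by $(\Nm(\fc\fq)\prod x^{(k)})^{-t'}$. By
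\eqref{est3}, the integral over $D$ is then entire in $t'$. For large $\Re t'$ it
unfolds to
\begin{multline*}
2^{-n-1}\,\Gamma_\R(t'+1)^{n-1}\sum_\fc\sum_{b\bmod U}
\frac{\chi^*(b\fc\fq)}{\Nm(b\fc\fq)^{t'}}\\
\times\Big\{\Gamma_\R(t+1)\Gamma_\R(t')\sgn b^{(1)}
+\Gamma_\R(t)\Gamma_\R(t'+1)\Big\}.
\end{multline*}
Every ideal occurs once for each signature of $b$. So the terms with
$\sgn b^{(1)}$ cancel, and we are left with
$\frac12\Gamma_\R(t)\Gamma_\R(t'+1)^nL^*(t')$. Now put $t'=0$ and note that
$\Gamma_\R(1)=1$.
\end{proof}

We have the expansions
\begin{align*}
\tfrac12\Gamma_\R(t)&=t^{-1}-\tfrac12(\gamma+\log\pi)+O(t),\\
(2\pi)^{-t}\Gamma(t)&=t^{-1}-(\gamma+\log2\pi)+O(t).
\end{align*}
By \eqref{c0} and Lemmas \ref{zeta} and \ref{torus},
$$c_0=R(\gamma+\log4\pi)-2\,\partial_1Z_\psi(0).$$
Together with \eqref{reduce}, this proves Proposition \ref{constant}.\qed

\section{The Chowla--Selberg formula for $p_K(\sigma,\sigma)$}
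We can now state the main theorem.

\begin{thm}\label{main}
Let $K$ be a CM field of degree $2n$, $F$ its maximal real subfield, $\chi$ the
character of $K/F$, and $\sigma:K\to\C$ an embedding. Then
$$\pi\,p_K(\sigma,\sigma)^2\sim\exp\left(\frac{Y(\chi,\sigma)}{L(0,\chi)}\right).$$
If $n\ge2$, then in the notation of Sections 3 and 4
$$\pi\,p_K(\sigma,\sigma)^2\sim\prod_{C\subset D}\ \prod_{b\in\Pi_C}
\Gamma_n\big(\sigma(b);m_0\sigma(v_1),\dots,m_0\sigma(v_n)\big)^{\psi(b)/R}.$$
\end{thm}

The case $n=1$ is the formula of Chowla and Selberg, so we assume $n\ge2$. The
proof occupies Sections 5.1--5.4. We shall integrate
\begin{equation}\label{lower}
E(\tau):=-2iy^2\frac{\partial\cE}{\partial\bar\tau}
=y\sum_{\nu\text{ of type one}}A(\nu)\,e(\Tr(\nu)\tau)\,e^{4\pi y\nu^{(1)}}
\end{equation}
against a weakly holomorphic form, and evaluate the result in two ways. The second
equality in \eqref{lower} follows from Proposition \ref{fourier}, and $E$ has
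weight $n-2$ for $\Gamma(N)$.

\subsection{Writing $E(\tau)$ with theta functions}
Let $\delta\in F$ be of type one. The space $V=K$ with the form
$Q(k)=\Tr_{F/\Q}(\delta k\bar k)$ has signature $(2n-2,2)$. The $\sigma$-eigenline
$z\subset V_\C$ is isotropic, $[z,\bar z]<0$, and $Q(k_z)=(\delta k\bar k)^{(1)}$.
In particular no nonzero vector of $V$ is orthogonal to $z$. For a fractional ideal
$\fB$ of $K$ put
$$\theta_{\fB,\delta}(\tau)=y\sum_{k\in\fB}e(Q(k)\tau)\,e^{4\pi yQ(k_z)}.$$

\begin{lem}\label{theta}
$E$ is a rational linear combination of finitely many $\theta_{\fB,\delta}$.
\end{lem}
\begin{proof}
Fix a fractional ideal $\fm$ of $F$. Consider the pairs $(\fB,\delta)$ with $\delta$
of type one and $\delta\,\Nm_{K/F}\fB=\fm^{-1}$. An element $k\in K^\times$ acts by
$(\fB,\delta)\mapsto(k\fB,\delta/k\bar k)$. There are finitely many orbits, since the
class number of $K$ is finite and $U^2$ has finite index in $U$. Each stabilizer is
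the group of roots of unity of $K$, of order $w_K$.

Let $\nu$ be of type one. The orbits of triples $(\fB,\delta,k)$ with $k\in\fB$ and
$\delta k\bar k=\nu$ correspond bijectively to the integral ideals $k\fB^{-1}$ of
relative norm $\nu\fm$. Therefore
$$y\sum_{\nu\text{ of type one}}r_K(\nu\fm)\,e(\Tr(\nu)\tau)e^{4\pi y\nu^{(1)}}
=\frac1{w_K}\sum_{(\fB,\delta)}\big(\theta_{\fB,\delta}(\tau)-y\big),$$
where the last sum is over the orbits. By the formula for $A(\nu)$, $E$ differs from
a rational combination of theta functions by a multiple of $y$. The difference has
weight $n-2$ for a congruence subgroup, and $y$ does not. So the multiple is zero.
\end{proof}

\subsection{The choice of a weakly holomorphic form}
We use the Galois action on Fourier expansions \cite[Thm.~3.3]{bn}. Let $f$ be a
modular form for $\Gamma(N')$, and let $\varsigma$ be an automorphism of $\C$ with
$\varsigma(e(1/N'))=e(l/N')$. Then
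\begin{equation}\label{galois}
(f|\beta)^\varsigma=f^\varsigma|\beta_l,\qquad
\beta_l\equiv\begin{pmatrix}\beta_{11}&l\beta_{12}\\ l^{-1}\beta_{21}&\beta_{22}
\end{pmatrix}\pmod{N'}.
\end{equation}
Multiplication by a power of the discriminant function extends this to weakly
holomorphic forms.

Let $\mathcal M$ be the space of weakly holomorphic forms of weight $2-n$ for
$\Gamma(N)$ which are holomorphic at the cusps in $\mathcal K$ and vanish at all
cusps outside $\mathcal K\cup\{\infty\}$. For each cusp in $\mathcal K$ choose a
matrix $\beta$ as in \eqref{cusp}. Let $w(f)$ be the sum of the constant terms of
the forms $f|\beta$.

\begin{lem}\label{choice}
There is $f\in\mathcal M$ with rational Fourier coefficients at $\infty$ and
$w(f)\ne0$.
\end{lem}
\begin{proof}
The order of the pole at $\infty$ is unrestricted. By the Riemann--Roch theorem we
can therefore prescribe the values at all other cusps, so $w$ is not identically
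zero on $\mathcal M$. The map $\beta\mapsto\beta_l$ permutes the cusps, fixes
$\infty$ and preserves $\mathcal K$. By \eqref{galois}, the forms in $\mathcal M$
with a pole of bounded order form a finite-dimensional space stable under
$\mathrm{Aut}(\C)$. Such a space has a basis with rational coefficients.
\end{proof}

We fix such an $f$, with Fourier coefficients $c_f(m)$ at $\infty$. Let $X_T$ be the
inverse image of $\mathcal F_T$ in the modular curve of $\Gamma(N)$.

\subsection{The integral of a theta function}
\begin{prop}\label{cm}
For each pair $(\fB,\delta)$ there are $w'\in\Q$ and $\ell'\in\Lambda$ such that, as
$T\to\infty$,
$$\int_{X_T}f\,\theta_{\fB,\delta}\,\frac{d\xi\,dy}{y^2}
=w'\Big(\log T+\gamma+\log4\pi-2\log|\pi p_K(\sigma,\sigma)^2|\Big)+\ell'+o(1).$$
\end{prop}
\begin{proof}
Take $V_\Z=m\fB$, with an integer $m$ such that $Q$ is integral on $V_\Z$ and
$\fB\subset V_\Z^\vee$. Let $\mathbf 1_\fB$ be the characteristic vector of
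$\fB/V_\Z$. As $V$ has even dimension, $\rho$ is trivial on $\Gamma(N')$ for some
multiple $N'$ of $N$. Put
$$\vec f=\sum_{\beta\in\Gamma(N')\backslash\SL_2(\Z)}(f|\beta)\,
\rho(\beta)^{t}\,\mathbf 1_\fB .$$
This is weakly holomorphic for the dual representation, and
$\sum_\alpha f_\alpha\theta_\alpha=\sum_\beta(f\theta_{\fB,\delta})|\beta$. So our
integral is a fixed positive rational multiple of the integral of
$\sum f_\alpha\theta_\alpha$ over $\mathcal F_T$.

We claim that $\vec f$ has rational coefficients. By \eqref{galois} it suffices to
check that $\rho(\beta)^\varsigma=\rho(\beta_l)$, and it is enough to do so for
unipotent generators. The matrix
$\left(\begin{smallmatrix}1&j\\0&1\end{smallmatrix}\right)$ acts diagonally by
$e(jQ(\alpha))$, and the assertion is clear. The matrix
$\left(\begin{smallmatrix}1&0\\j&1\end{smallmatrix}\right)$ has the entries
$$|V_\Z^\vee/V_\Z|^{-1}\sum_{\alpha''}e\big(-jQ(\alpha'')+[\alpha'',\alpha-\alpha']\big),$$
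and the assertion follows from the substitution $\alpha''\mapsto l^{-1}\alpha''$.
The coefficients have bounded denominators. Thus Theorem \ref{borcherds} applies to
a positive integer multiple of $\vec f$.

The point $z$ is a CM point, so it is defined over $\Qb$. It lies on no special
divisor. Hence $\Psi(z)$ is a nonzero algebraic multiple of $v^{\otimes c(0,0)}$,
where $v$ is a $\Qb$-rational generator of $\boldsymbol\omega_z$. The Hodge structure
of $V$ at $z$ satisfies the hypothesis of Lemma \ref{period}. Therefore
$-[v,\bar v]\sim|\pi p_K(\sigma,\sigma)^2|^2$, and
$$\Theta^{\rm reg}(\vec f,z)\equiv-c(0,0)\log\|v\|^2
\equiv c(0,0)\big(\gamma+\log4\pi-2\log|\pi p_K(\sigma,\sigma)^2|\big).$$
The proposition follows from the definition of $\Theta^{\rm reg}$.
\end{proof}

\subsection{Proof of the main theorem}
The $1$-form $f\cE\,d\tau$ is invariant under $\Gamma(N)$, and its differential is
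$-fE\,d\xi\,dy/y^2$. By Stokes' theorem
$$\int_{X_T}fE\,\frac{d\xi\,dy}{y^2}
=\sum_{\text{cusps }\beta\infty}\int_0^N\big((f\cE)|_2\beta\big)(\xi+iT)\,d\xi .$$
There are three kinds of cusps.

At a cusp outside $\mathcal K\cup\{\infty\}$, the form $f$ decays exponentially and
$\cE$ grows at most polynomially. The contribution is $o(1)$.

At $\infty$, Proposition \ref{fourier} gives the contribution
$$N\sum_{m>0}c_f(-m)B(m)-N\sum_{\nu\text{ of type one}}
c_f(-\Tr\nu)A(\nu)\,\Gamma(0,4\pi T|\nu^{(1)}|).$$
The first sum is finite and lies in $\Lambda$. The second converges absolutely for
$T=1$, and each term decreases to zero in absolute value. So it is $o(1)$.

At the cusps in $\mathcal K$ we use Proposition \ref{constant}. Altogether,
$$\int_{X_T}fE\,\frac{d\xi\,dy}{y^2}
=Nw(f)R\left(\log T+\gamma+\log4\pi-\frac{2\,\partial_1Z_\psi(0)}R\right)+\ell+o(1)$$
with $\ell\in\Lambda$.

On the other hand, by Lemma \ref{theta} and Proposition \ref{cm}, the same integral is
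$$w''\Big(\log T+\gamma+\log4\pi-2\log|\pi p_K(\sigma,\sigma)^2|\Big)+\ell''+o(1)$$
with $w''\in\Q$ and $\ell''\in\Lambda$. The coefficients of $\log T$ must agree, so
$w''=Nw(f)R$. This number is therefore rational and nonzero. Comparing the constant
terms and dividing by $2w''$, we obtain
$$\log|\pi p_K(\sigma,\sigma)^2|\equiv\partial_1Z_\psi(0)/R .$$
Since $p_K(\sigma,\sigma)\sim|p_K(\sigma,\sigma)|$, the two assertions of Theorem
\ref{main} follow from \eqref{compare} and \eqref{barnes}.\qed

\subsection{Consequences and examples}
\begin{cor}\label{two}
Yoshida's conjecture \eqref{conj} holds for every totally real field $F$ and every
CM field $K$ such that $K/F$ is abelian of exponent two.
\end{cor}
\begin{proof}
Each odd character $\chi$ of $H$ cuts out a quadratic CM extension $K_\chi$ of $F$.
By properties (2) and (3) of the period symbol and Theorem \ref{main},
$$\sum_{h\in H}\chi(h)\log|p_K(\sigma,\sigma h)|
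\equiv2\log|p_{K_\chi}(\sigma,\sigma)|
\equiv\frac{Y(\chi,\sigma)}{L(0,\chi)}-\log\pi .$$
For even $\chi$ the left side is $\equiv0$ by (2). All the characters are rational, so
Fourier inversion on $H$ gives \eqref{conj}.
\end{proof}

A K3 surface has {\it complex multiplication by $K$} if its rational transcendental
Hodge structure $T$ is one-dimensional over the CM field $K=\mathrm{End}(T)$.

\begin{cor}\label{k3}
Let $X$ be a K3 surface over $\Qb$ with complex multiplication by $K$, acting on
$H^{2,0}(X)$ through $\sigma$. Every nonzero period of a $\Qb$-rational holomorphic
$2$-form on $X$ is
$$\sim\pi\exp\big(Y(\chi,\sigma)/L(0,\chi)\big).$$
\end{cor}
\begin{proof}
The Kuga--Satake correspondence is absolutely Hodge \cite{andre}. So Lemma
\ref{period} applies to $T(1)$, and the periods are
$\sim2\pi i\cdot\pi p_K(\sigma,\sigma)^2$. Now use Theorem \ref{main}.
\end{proof}

For $n=1$ and $K$ of discriminant $-d$, the first formula of Theorem \ref{main} is the
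classical one:
$$\pi\,p_K(\sigma,\sigma)^2\sim\prod_{a=1}^{d-1}\Gamma(a/d)^{\chi(a)/L(0,\chi)}.$$

For $n=2$, let $\epsilon$ generate $U$. We can take the cones spanned by consecutive
powers of $\epsilon$, and then $D$ contains a single two-dimensional cone $C$. For
every quartic CM field containing $F$, Galois or not, we obtain
$$\pi\,p_K(\sigma,\sigma)^2\sim\prod_{b\in\Pi_C}
\Gamma_2\big(\sigma(b);m_0,m_0\sigma(\epsilon)\big)^{\psi(b)/R}.$$

Finally, let $\sigma$ run over a CM type of any CM field $K$. Shintani's formula says
that the numbers $Y(\chi,\sigma)$ add up to $L'(0,\chi)$. The product of our $n$
identities is therefore
$$\pi^n\prod_\sigma p_K(\sigma,\sigma)^2\sim\exp\big(L'(0,\chi)/L(0,\chi)\big).$$
This is the averaged Colmez formula of \cite{aghm}, \cite{yz}, taken modulo $\Lambda$.
It was not used in the proof.

\end{document}
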